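# Hall rays in every dimension and the structure of the multidimensional Lagrange spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lagrange spectrum of $m\times n$ matrices, $m+n\ge3$, contains a Hall ray for arbitrary norms. We also find the first-order asymptotics of the Hausdorff dimension of its level sets. For vectors and linear forms we show that the whole spectrum is an interval followed by a countable set, and that values above the interval come only from bases of number fields. For the Euclidean plane, the interval stops short of the top of the spectrum.

## 1. Introduction

Fix $m,n\ge1$ with $d=m+n\ge3$, and norms $\rho$ on $\mathbb R^m$ and $\rho'$ on $\mathbb R^n$. The *Lagrange constant* of a real $m\times n$ matrix $A$ is
$$\ell(A)=\liminf_{\mathbf q\in\mathbb Z^n,\ \mathbf q\to\infty}\ \rho'(\mathbf q)^n\min_{\mathbf p\in\mathbb Z^m}\rho(A\mathbf q-\mathbf p)^m .$$
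The *Lagrange spectrum* $\mathbb L$ is the set of values of $\ell$, and $L=\sup\mathbb L<\infty$. A *Hall ray* is an interval $[0,c)\subset\mathbb L$ with $c>0$. For $n=1$, the map $c\mapsto c^{-1/m}$ gives the normalization of [CWZ]. For sets of matrices, $\dim$ denotes Hausdorff dimension, with $\dim\emptyset=0$.

### Previous results

For real numbers, Hall [H] proved that a ray exists. The level sets of $\ell$ were studied by Moreira [M] and Moreira–Villamil [MV]. For $d\ge3$, the best results known to us are the following.

* Cheung, Wang and Zhang [CWZ] proved that for $(m,n)=(2,1)$ and any norm there is a Hall ray, with uncountable level sets. They ask whether a ray exists in every dimension, and whether the dimension of the level sets tends to the full dimension. They leave open whether the ray is the entire spectrum or is accompanied by a dense part, possibly with alternating countable and uncountable pieces.
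* Kleinbock [K] proved that $\mathbb L$ is dense in $[0,L]$, for all $m,n$ and all norms.
* Ward [W] obtained a Hall ray for $m=n$ and supremum norms. For $n=1$ and the Euclidean norm, he bounded from below the dimension of the set where $\ell$ lies in a thin window near $0$.
* Simmons [Si] proved that, with $V_\rho,V_{\rho'}$ the volumes of the unit balls,
$$\dim\{\ell\ge c\}=mn-\theta c+o(c)\quad(c\to0),\qquad \theta=\frac{V_\rho V_{\rho'}}{2\zeta(d)}\cdot\frac{mn}{d}.\tag{1.1}$$
He states this for a set lying between $\{\ell>c\}$ and $\{\ell\ge c\}$, which is equivalent.

### New results

**Theorem A.** *For all $m,n$ with $m+n\ge3$ and all norms, $\mathbb L$ contains a Hall ray. For $c>0$,*
$$\dim\{\ell=c\}=\dim\{\ell\ge c\}\tag{1.2}$$
*whenever the right side exceeds $mn-1$. In particular,*
$$\dim\{\ell=c\}=mn-\theta c+o(c)\qquad(c\to0).$$

When $\min(m,n)=1$, we say that $A$ is *of Perron type* if $1$ and the entries of $A$ form a $\mathbb Q$-basis of a real number field. There are countably many such $A$.

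**Theorem B.** *Let $\min(m,n)=1$ and $m+n\ge3$, with arbitrary norms. Put*
$$c_*=\sup\{\ell(A):A\text{ is not of Perron type}\}.$$
*Then $c_*>0$, and the following hold.*

1. *For $0\le c<c_*$, the set $\{\ell=c\}$ has uncountable intersection with every nonempty open set.*
2. *$\mathbb L=[0,c_*)\cup\mathcal C$, where $\mathcal C\subset[c_*,L]$ is at most countable.*
3. *Equality (1.2) holds for every $c>0$.*

Thus $c_*$ is the endpoint of the maximal Hall ray, and countable and uncountable pieces cannot alternate. Unlike in dimension one, there is no uncountable transitional part. The next theorem shows that the countable part does occur.

**Theorem C.** *Let $(m,n)=(2,1)$, with Euclidean norms. Then $c_*<L=2/\sqrt{23}$. In particular, $\mathbb L$ is not an interval.*

By Kleinbock's theorem, the Euclidean spectrum is therefore an interval followed by a countable dense part, and it is not closed. We do not compute $c_*$ or decide whether $c_*\in\mathbb L$.

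### Method

As in [K], we move compact invariant sets of a diagonal flow by its centralizer and use an intermediate value argument. As in [CWZ], we concatenate orbit segments while tracking the centralizer coordinate. Making sparse insertions to preserve dimension is an idea familiar from [M] and [W].

The new ingredient is an algebraic group attached to any bounded orbit, namely the Zariski closure of its close returns. If this group is large enough, arbitrarily small jumps between orbit segments accumulate to an unbounded drift along the centralizer. For vectors and linear forms, this can fail only in the Perron case.

## 2. Preliminaries

Let $G=\mathrm{SL}_d(\mathbb R)$, and let $X$ be the space of unimodular lattices in $\mathbb R^d=E^+\oplus E^-$, where $E^+=\mathbb R^m\times0$ and $E^-=0\times\mathbb R^n$. Put
$$g_t=\begin{pmatrix}e^{nt/d}I_m&0\\0&e^{-mt/d}I_n\end{pmatrix},\qquad u_B=\begin{pmatrix}I_m&B\\0&I_n\end{pmatrix}.$$
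Let $U=\{u_B\}$, let $U^-$ be its transpose, and let $Z\subset G$ be the block diagonal subgroup. Then $g_tu_Bg_{-t}=u_{e^tB}$. Conjugation by $g_t$ scales $U^-$ by $e^{-t}$ and fixes $Z$ pointwise. For $z\in Z$, define $z\cdot B$ by $zu_Bz^{-1}=u_{z\cdot B}$.

The stabilizer of $E^-$ is $ZU^-$. In the chart $B\mapsto u_BE^-$ of the Grassmannian, $g_t$ acts as multiplication by $e^t$.

Give $G$ the right-invariant Riemannian metric defined by the Hilbert–Schmidt norm, and give $X$ the quotient metric. Write $|h|=\operatorname{dist}(h,I)$, so that $\operatorname{dist}(hx,x)\le|h|$ and $|u_B|\le\|B\|$. Elements of a compact subset of $G$ act on $X$ with a common Lipschitz constant. We write $\mathcal N_\epsilon(C)$ for the open $\epsilon$-neighbourhood of $C$.

**Dani's correspondence.** Let
$$\phi(x)=\min_{(\mathbf p,\mathbf q)\in x\setminus0}\max(\rho(\mathbf p),\rho'(\mathbf q))^d.$$
Then ([D]; see [K, Proposition 1.2])
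$$\ell(A)=\liminf_{t\to\infty}\phi(g_tu_A\mathbb Z^d).\tag{2.1}$$
Indeed, the infimum of $\max(\rho,\rho')^d$ on the $g_t$-orbit of $(\mathbf p,\mathbf q)$ is $\rho(\mathbf p)^m\rho'(\mathbf q)^n$. For nonzero $\mathbf p,\mathbf q$ it is attained at $e^t=\rho'(\mathbf q)/\rho(\mathbf p)$. If $A\mathbf q\in\mathbb Z^m$ for some integral $\mathbf q\ne0$, both sides of (2.1) vanish. Otherwise the shortest vectors have $\mathbf q\to\infty$ as $t\to\infty$, and (2.1) follows.

Until Section 8 we use only that $\phi>0$ is continuous and that $\{\phi\ge c\}$ is compact for each $c>0$. Such a function is uniformly continuous. Hence, apart from the asymptotic formula, Theorems A and B hold for every such $\phi$, with (2.1) as the definition of $\ell$. Taking $\phi=1/(1+F)$ covers the height functions $F$ of [CWZ].

For every such $\phi$, the set $\{\ell>0\}$ consists of the badly approximable matrices. It has measure zero and dimension $mn$ [Sc].

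We use the following consequence of the equidistribution of expanding horospheres [KM].

**(E)** If $\mathcal W$ is a nonempty open set of matrices and $O\subset X$ is nonempty and open, then for every large $t$ there is $A\in\mathcal W$ with $g_tu_A\mathbb Z^d\in O$.

**Gluing.** A *segment* $(q,T)$ starts at $q\in X$, ends at $g_Tq$, and has *trace* $\{g_tq:0\le t\le T\}$.

Every $h$ near $I$ is uniquely a product $\kappa vu$ with $\kappa\in Z$, $v\in U^-$, $u\in U$, all of size $O(|h|)$. So for nearby points $p,q$ of a compact set we can write
$$q=\kappa v\,u_{B}\,p,\qquad B=B(p,q),\qquad |\kappa|,|v|,\|B\|=O(\operatorname{dist}(p,q)),\tag{2.2}$$
with $B$ continuous. Then
$$g_tu_Bp=u_{e^tB}\,g_tp=(g_tv^{-1}g_{-t})\kappa^{-1}g_tq.\tag{2.3}$$
The orbit of $u_Bp$ therefore follows that of $p$ for $t\le0$ and that of $q$ for $t\ge0$. In this way a segment ending at $p$ can be *glued* to a segment starting at $q$. The error is $O(\operatorname{dist}(p,q))$ at all times, independently of the lengths.

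**Lemma 2.1.** *Let $\min(m,n)=1$. Suppose that $g_tu_A\mathbb Z^d=hy$, where $y\in X$ and $h\in G$ preserves $E^-$. Suppose that $\operatorname{End}_{\mathbb Q}(\mathbb Qy)$ contains a field $F$ of degree $d$ commuting with the flow. Then $A$ is of Perron type.*

*Proof.* The map $f=h^{-1}g_tu_A$ sends $\mathbb Z^d$ to $y$ and $u_{-A}E^-$ to $E^-$. So $f^{-1}Ff$ consists of rational matrices preserving $u_{-A}E^-$. A generator of this field has irreducible characteristic polynomial. It has the real eigenvector $(-A,1)$ if $n=1$, and the real left eigenvector $(1,A)$ if $m=1$.

The corresponding eigenvalue $\beta$ is simple, so the $d$ coordinates lie in $\mathbb Q(\beta)$. They are linearly independent over $\mathbb Q$, since the smallest rational subspace containing the eigenvector is invariant. ∎

## 3. The algebraic group of a bounded orbit

Let $x\in X$ have bounded forward orbit, let $K$ be its $\omega$-limit set, and let $y\in K$. We call $(K,y)$ a *base*. The set $K$ is compact and invariant under all $g_t$. Fix $t_i\to\infty$ and $h_i\to I$ with
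$$g_{t_i}x=h_iy.\tag{3.1}$$
In this section, rationality refers to the $\mathbb Q$-structure $\mathbb Qy$ of $\mathbb R^d$. The parameter $\eta>0$ is always sufficiently small.

An *$\eta$-loop* is a segment $(hy,T)$ such that
$$g_Thy=h'y,\qquad |h|,|h'|<\eta,\qquad T>1/\eta,$$
and whose trace lies in $\mathcal N_\eta(K)$. Its *matrix* $\gamma=h'^{-1}g_Th$ preserves the lattice $y$. Let $\Lambda_\eta$ be the set of these matrices. It contains $h_j^{-1}g_{t_j-t_i}h_i$ for $1\ll i\ll j$.

**Lemma 3.1.** *The matrix of an $\eta$-loop $(q,T)$ has a normal form*
$$\gamma=w^{-1}v^{-1}g_Tu,\qquad w\in Z,\quad v\in U^-,\quad u=u_B\in U,$$
*with $|w|,|v|,|u|=O(\eta)$ and $\|B-B(y,q)\|\le e^{-T}$. The segment $(uy,T)$ ends at $vwy$, and its trace lies in $\mathcal N_{O(\eta)}(K)$.*

*Proof.* Write $h=\kappa_1v_1u_1$, so that $u_1=u_{B(y,q)}$. Decompose the small element $h'^{-1}\kappa_1g_Tv_1g_{-T}$ as $w^{-1}v^{-1}u_2$, and put $u=(g_{-T}u_2g_T)u_1$. This gives the normal form. For $0\le t\le T$, the points $g_tuy$, $g_tu_1y$ and $g_tq$ are within $O(\eta)$ of each other. ∎

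We call $w$ the *drift* of the loop.

The Zariski closures of the sets $\Lambda_\eta$ in $\mathrm{SL}_d(\mathbb C)$ decrease as $\eta\downarrow0$. By Noetherianity, they equal a fixed variety $M$ for all small $\eta$.

**Lemma 3.2.** *$M$ is a connected algebraic group, defined over $\mathbb Q$ and containing every $g_t$. Its real Lie algebra therefore splits as $\mathfrak m=\mathfrak m^-\oplus\mathfrak m^0\oplus\mathfrak m^+$, with summands tangent to $U^-$, $Z$, $U$. Moreover:*

* (a) *In Lemma 3.1, $u\in\exp\mathfrak m^+$ and $\log w\in\mathfrak m^0$.*
* (b) *$\dim\mathfrak m^+=\dim\mathfrak m^-$.*
* (c) *Every rational $\mathfrak m$-invariant subspace $W\subset\mathbb R^d$ satisfies $n\dim(W\cap E^+)=m\dim(W\cap E^-)$.*

*Proof.* Consider two $\eta$-loops with matrices $\gamma=h'^{-1}g_Th$ and $\tilde\gamma=\tilde h'^{-1}g_{S}\tilde h$. Writing $\tilde hh'^{-1}=\kappa vu$, we get
$$\tilde\gamma\gamma=\big(\tilde h'^{-1}\kappa\, g_Svg_{-S}\big)\,g_{S+T}\,\big(g_{-T}ug_T\,h\big).$$
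This is the matrix of the glued segment, so $\Lambda_\eta\Lambda_\eta\subset\Lambda_{O(\eta)}$. Thus $M$ is a nonempty Zariski closed subsemigroup of $\mathrm{SL}_d(\mathbb C)$, and hence a group. It is defined over $\mathbb Q$ because $\Lambda_\eta$ consists of rational points.

By Chevalley's theorem, $M$ is the stabilizer of a line $\mathbb C\xi$ in an algebraic representation of $\mathrm{SL}_d(\mathbb C)$. Suppose that $\xi$ has nonzero components in two eigenspaces of the flow, with eigenvalues $e^{\beta t}$ and $e^{\beta't}$, where $\beta\ne\beta'$ are real. Let $f$ denote the ratio of the norms of these two components. For every $\eta$-loop we have $g_Th\xi\in\mathbb Ch'\xi$, so
$$e^{(\beta-\beta')T}f(h\xi)=f(h'\xi).$$
This is impossible as $\eta\to0$. So $\xi$ is an eigenvector of the flow, and $g_t\in M$.

(a) The orbit $ME^-$ is a smooth locally closed subvariety of the complex Grassmannian. Its tangent space at $E^-$ is $\mathfrak m^+_{\mathbb C}$. It contains the ray
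$$\{g_t\gamma^{-1}E^-:t\in\mathbb R\}=\{u_{-e^tB}E^-:t\in\mathbb R\},$$
which issues from $E^-$. Hence $u=u_B\in\exp\mathfrak m^+$. The same argument applied to $\gamma E^+$ gives $w^{-1}v^{-1}w\in\exp\mathfrak m^-$.

Since $\gamma=(w^{-1}v^{-1}w)w^{-1}g_Tu$, the small element $w$ lies in $M\cap Z$. So $\log w\in\mathfrak m^0$. This also places $\Lambda_\eta$ in the identity component of $M$, so $M$ is connected.

(b), (c) Each $\gamma\in\Lambda_\eta$ preserves a lattice in $\mathfrak m$ and a lattice in $W$. So it has determinant $\pm1$ on both spaces. By Zariski density, the same holds for $g_t$. ∎

Call the base **rich** if either $\dim\mathfrak m^+=mn$, or $\min(m,n)=1$ and $\mathfrak m^+\neq0$.

A *block group* is a group $N=\mathrm{SL}(W_1)\times\dots\times\mathrm{SL}(W_a)\subset G$, with $a\ge1$, arising from a decomposition $\mathbb R^d=W_0\oplus W_1\oplus\dots\oplus W_a$. Here each $W_i$ with $i\ge1$ is a real or complex vector space of dimension at least $2$ over its field. Let $D_0$ be the infinitesimal generator of $g_t$.

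**Lemma 3.3.**

* (a) *If the base is rich, there are a block group $N\subset Z$, with Lie algebra $\mathfrak n$, and an abelian subalgebra $\mathfrak t\subset\operatorname{Lie}Z$ such that*
$$\mathfrak n\subset\mathfrak m^0\subset\mathfrak n\oplus\mathfrak t\oplus\mathbb RD_0.$$
*The three summands commute, and the stabilizer of $y$ in $\exp\mathfrak t$ is cocompact.*
* (b) *If $\min(m,n)=1$, $x=u_A\mathbb Z^d$, and the base is not rich, then $A$ is of Perron type.*

*Proof.* If $\dim\mathfrak m^+=mn$, then $\mathfrak m=\mathfrak{sl}_d$ by Lemma 3.2(b). Take $\mathfrak t=0$ and $N=\mathrm{SL}(E^+)\times\mathrm{SL}(E^-)$, omitting a trivial factor.

Now let $\min(m,n)=1$. One of $E^\pm$ is a line $\mathbb R\mathbf e$. Call the other $E'$.

By Lemma 3.2(c), $\mathbb Qy$ is a simple $\mathfrak m_{\mathbb Q}$-module. So $\mathbb C^d$ is semisimple, and Galois conjugation permutes its isotypic components $V_1,\dots,V_k$ transitively. The eigenvalue of $D_0\in\mathfrak m$ on $\mathbf e$ is simple. Hence $\mathbf e$ lies in one component, say $V_1$, and that component is irreducible. It follows that all the $V_j$ are irreducible, of dimension $r=d/k$. The commutant $F$ of $\mathfrak m_{\mathbb Q}$ is then a number field of degree $k$, and $F\otimes\mathbb C$ consists of the maps that are scalar on each $V_j$.

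We have $V_1=\mathbb C\mathbf e\oplus V_1'$, where $V_1',V_2,\dots,V_k\subset E'_{\mathbb C}$. One of $\mathfrak m^\pm_{\mathbb C}$, say $\mathfrak a$, lies in $\operatorname{Hom}(\mathbb C\mathbf e,V_1')$. The other lies in $\operatorname{Hom}(V_1',\mathbb C\mathbf e)$. The subspace $\mathbb C\mathbf e+\mathfrak a\mathbf e$ is $\mathfrak m$-invariant, so it equals $V_1$. By Lemma 3.2(b), both inclusions are therefore equalities, and $\dim\mathfrak m^\pm=r-1$. These two spaces generate $\mathfrak{sl}(V_1)$. Galois conjugation now gives
$$\bigoplus_j\mathfrak{sl}(V_j)\subset\mathfrak m_{\mathbb C}\subset\bigoplus_j\mathfrak{gl}(V_j).\tag{3.2}$$

Suppose that the base is rich, so $r\ge2$. Let $N$ be the group of real points of $\mathrm{SL}(V_1')\times\prod_{j\ge2}\mathrm{SL}(V_j)$. It is nontrivial because $d\ge3$. It is a block group, with a complex factor for each pair $V_j\neq\overline{V_j}$.

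Let $\mathfrak t$ be the trace-zero part of $F\otimes\mathbb R$. Taking centralizers of $D_0$ in (3.2) gives the inclusions in (a). Cocompactness is Dirichlet's unit theorem for the order $\{\alpha\in F:\alpha y\subset y\}$.

Suppose instead that the base is not rich. Then $r=1$, the field $F$ has degree $d$, and $M$ commutes with the flow. So $h_j^{-1}g_{t_j-t_i}h_i$ preserves $E^-$ for $1\ll i\ll j$. That is,
$$h_iE^-=g_{t_i-t_j}h_jE^-.$$
Letting $j\to\infty$ gives $h_iE^-=E^-$. Now (3.1) and Lemma 2.1 prove (b). ∎

## 4. Small drifts generate unbounded motion

We cannot assume that the inverse of a drift is a drift, so we work with semigroups.

**Lemma 4.1.** *Let $\Sigma$ be a closed subsemigroup of a block group $N$. Suppose that $I$ is an accumulation point of $\Sigma$, and that every $\operatorname{Ad}(\Sigma)$-invariant subspace of $\mathfrak n$ is an ideal. Then $\Sigma y$ is unbounded for every $y\in X$.*

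*Proof.* We begin with the usual accessibility argument from control theory. Taking limits of powers of elements tending to $I$, we find $0\ne\xi\in\mathfrak n$ with $\exp(t\xi)\in\Sigma$ for all $t\ge0$. The span $\mathfrak n'$ of $\operatorname{Ad}(\Sigma)\xi$ is an ideal. It is the Lie algebra of a product $N'$ of factors of $N$.

For every $\sigma\in\Sigma$, the set $\operatorname{Ad}(\sigma\Sigma)\xi$ also spans $\mathfrak n'$. So we can successively choose $\sigma_1,\dots,\sigma_l\in\Sigma$ such that the vectors $\operatorname{Ad}(\sigma_1\cdots\sigma_j)\xi$, $1\le j\le l$, form a basis of $\mathfrak n'$. The map
$$(s_1,\dots,s_l)\longmapsto\sigma_1\exp(s_1\xi)\cdots\sigma_l\exp(s_l\xi)\in N'\sigma_1\cdots\sigma_l$$
is a local diffeomorphism at $0$, and it sends the positive orthant into $\Sigma$.

Fix a factor $N_1=\mathrm{SL}(W_1)$ of $N'$. Call $b\in\Sigma$ *interior* if $\Sigma$ contains a neighbourhood of $b$ in $N_1b$. We have shown that interior elements exist. They remain interior under small perturbations in $N_1$ and under taking positive powers.

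Perturb an interior element so that its $N_1$-component has distinct eigenvalues with arguments in $\pi\mathbb Q$, and then take a suitable power. We obtain an interior $b$ whose $N_1$-component, in some basis of $W_1$, is diagonal with positive nonincreasing entries.

Let $P\subset N_1$ be the connected group of upper triangular matrices with positive diagonal. Let $O$ be the set of $h\in P$ such that all entries of $h-I$ have modulus less than $\epsilon$. For small $\epsilon$ we have $Ob\subset\Sigma$. Also $b^{-1}Ob\subset O$. Hence
$$O^jb^j\subset(Ob)^j\subset\Sigma\qquad(j\ge1).$$
The sets $O^j$ increase to $P$.

Suppose that $\Sigma y$ is bounded, and let $y'$ be a limit point of $b^jy$. Then $Py'\subset\overline{\Sigma y}$. By Gram–Schmidt, $N_1$ is the product of a compact group and $P$, so $N_1y'$ is bounded.

By Minkowski's theorem, however, $y'$ has nonzero vectors whose component in $\bigoplus_{i\ne1}W_i$ is arbitrarily small. The group $N_1$ is transitive on $W_1\setminus0$, so it can make the $W_1$-component arbitrarily small too. This contradicts Mahler's compactness criterion. ∎

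**Proposition 4.2.** *Let $(K,y)$ be rich. For every small $\eta$, the semigroup $\Delta_\eta$ generated by the drifts of $\eta$-loops has the property that $\Delta_\eta K$ is unbounded.*

*Proof.* By Lemmas 3.2(a) and 3.3(a), each drift is a commuting product $w=\nu\tau g_t$, with $\nu\in N$, $|\nu|=O(\eta)$ and $\tau\in\exp\mathfrak t$. Let $\Sigma$ be the closed semigroup generated by these elements $\nu$.

The projection $\kappa vu\mapsto\kappa$ is a regular map on the Zariski open set of matrices with invertible upper left block. It fixes $N\subset M$ pointwise and sends the matrix of a loop to $w^{-1}g_T$. Since $\Lambda_\eta$ is Zariski dense in $M$, the Zariski closure of the elements $w^{-1}g_T$ contains $N$. These elements act on $\mathfrak n$ as $\operatorname{Ad}(\nu)^{-1}$. So every subspace of $\mathfrak n$ invariant under all the $\operatorname{Ad}(\nu)$ is an ideal.

The same holds for every smaller $\eta$. In particular, there are elements $\nu\ne I$ arbitrarily close to $I$. By Lemma 4.1, $\Sigma y$ is unbounded.

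Finally, cocompactness in Lemma 3.3(a) gives
$$\nu_1\cdots\nu_j\,y=\tau_0\,w_1\cdots w_j\,g_ty$$
for some $t\in\mathbb R$ and some $\tau_0$ in a fixed compact subset of $\exp\mathfrak t$. Since $g_ty\in K$, the set $\Delta_\eta K$ is unbounded. ∎

## 5. Approaching a prescribed level

Let $C\subset X$ be compact and $w\in Z$. An *$\eta$-realization* of $(C,w)$ is a segment $(q,T)$ with
$$T>1/\eta,\qquad \operatorname{dist}(q,y)<\eta,\qquad\operatorname{dist}(w^{-1}g_Tq,y)<\eta,$$
whose trace is at Hausdorff distance less than $\eta$ from $C$. We call $(C,w)$ a *route* if it has an $\eta$-realization for every $\eta>0$.

By (3.1), $(K,I)$ is a route. If $(C,w)$ and $(C',w')$ are routes, then so is their product
$$(C,w)(C',w')=(C\cup wC',\,ww').$$
To see this, glue a realization of the first to the $w$-translate of a realization of the second.

**Lemma 5.1.** *Consider an $\eta$-loop with normal form $w^{-1}v^{-1}g_Tu$.*

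* (a) *There is a sequence of segments with traces in $\mathcal N_{O(\eta)}(K)$, lengths tending to infinity, starting points tending to $uy$, and endpoints tending to $wy$.*
* (b) *There is a route $(C,w)$ with $K\subset C\subset\mathcal N_{O(\eta)}(K)$.*

*Proof.* Let $(q_i,T_i)$ be a $1/i$-realization of $(K,I)$. For (a), glue $(uy,T)$, which ends at $vwy$, to $(vwq_i,T_i)$. The gluing error tends to zero. The second segment ends at $(g_{T_i}vg_{-T_i})wg_{T_i}q_i$, which tends to $wy$.

For (b), glue in front the segment $((g_{-T_i}ug_{T_i})q_i,T_i)$. Its starting point tends to $y$ and its endpoint tends to $uy$. All the traces lie in $\mathcal N_{O(\eta)}(K)$, so a subsequence converges in the Hausdorff metric. This gives a route with second coordinate $w$. Multiply it on the left by $(K,I)$. ∎

For the rest of this section and the next, fix a rich base and a number $c$ with $0<c<\min\phi(K)$. Put
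$$\mathcal Z=\{z\in Z:\min\phi(zK)>c\}.$$
This is an open subset of $Z$ containing $I$.

**Proposition 5.2.** *For every $z\in\mathcal Z$ and $\delta>0$, there is a route $(C,w)$ with*
$$c<\min\phi(zC)<c+\delta,\qquad zw\in\mathcal Z.\tag{5.1}$$

*Proof.* Choose $\epsilon>0$ such that $\operatorname{dist}(p,q)<\epsilon$ implies $|\phi(zp)-\phi(zq)|<\delta$. By Proposition 4.2 and Lemma 5.1(b), there are routes $(C_i,w_i)$, $1\le i\le j$, with
$$|w_i|<\epsilon,\qquad K\subset C_i\subset\mathcal N_\epsilon(K),\qquad\min\phi(zw_j\cdots w_1K)\le c.$$
We multiply these routes, adding each new one at the *beginning*:
$$(K_0,\omega_0)=(K,I),\qquad (K_i,\omega_i)=(C_i,w_i)(K_{i-1},\omega_{i-1}).$$
Then $\omega_i=w_i\cdots w_1$ and $K_i\supset K\cup\omega_iK$. Because of the order of multiplication,
$$K_i=C_i\cup w_iK_{i-1}\subset\mathcal N_\epsilon(K_{i-1}).$$

So the sequence $\min\phi(zK_i)$ drops by less than $\delta$ at each step. It starts above $c$ and ends at or below $c$. Hence one of its terms lies in $(c,c+\delta)$. The corresponding route satisfies (5.1), because $\omega_iK\subset K_i$. ∎

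## 6. Attaining the level exactly

### One step

A *state* is a tuple $(A,t,z,p)$ with $z\in Z$, $p$ near $y$, and $g_tu_A\mathbb Z^d=zp$. Let $(q,T)$ be a segment with $g_Tq=wq'$, where $w\in Z$ and $q,q'$ are near $y$. Write $q=\kappa vu_Bp$ as in (2.2), and define
$$A'=A+e^{-t}z\cdot B,\qquad z'=z\kappa^{-1}w,\qquad p'=(\kappa^{-1}w)^{-1}(g_Tv^{-1}g_{-T})(\kappa^{-1}w)q'.\tag{6.1}$$
Then $g_tu_{A'}\mathbb Z^d=zu_Bp$. By (2.3), $(A',t+T,z',p')$ is again a state. We say that it is obtained by *following* the segment.

Uniformly for $z,w$ in compact sets, the four quantities
$$\|z\cdot B\|,\qquad\sup_{s\ge0}\operatorname{dist}(g_{t+s}u_{A'}\mathbb Z^d,zg_sq),\qquad\operatorname{dist}(z',zw),\qquad e^T\operatorname{dist}(p',q')\tag{6.2}$$
are $O(\operatorname{dist}(p,q))$. When following a loop, we apply (6.1) with $w=I$.

### Choice of parameters

Put $Z_1=\{I\}$. Given a compact set $Z_k\subset\mathcal Z$, choose a compact neighbourhood $Z_k'\subset\mathcal Z$ of it.

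For a fixed route, condition (5.1) is open in $z$. So we can cover $Z_k'$ by finitely many compact sets, on each of which a single route satisfies (5.1) with $\delta=1/k$. Assign to $z\in Z_k'$ the route $(C_{k,z},w_{k,z})$ of the first set containing it. The points $zw_{k,z}$ lie in a compact subset of $\mathcal Z$. Let $Z_{k+1}\subset\mathcal Z$ be a compact neighbourhood of that subset.

Choose $0<\epsilon_k\le2^{-k-1}$ so that, within $Z$,
$$\mathcal N_{\epsilon_k}(Z_k)\subset Z_k',\qquad \mathcal N_{\epsilon_k}(\{zw_{k,z}:z\in Z_k'\})\subset Z_{k+1}.$$
Next choose a decreasing sequence of small numbers $\eta_k>0$ such that, for every $z\in Z_k'$:

* the quantities (6.2) are less than $\epsilon_k$ whenever $w\in\{I,w_{k,z}\}$ and $\operatorname{dist}(p,q)\le3\eta_k$;
* $z$ sends $\eta_k$-close points to $\epsilon_k$-close points.

Finally, fix an $\eta_{k+1}$-realization of each of the finitely many routes $(C_{k,z},w_{k,z})$. Let $R_k$ be the largest of their lengths.

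### The construction

Let $\mathcal W$ be a nonempty open set of matrices. By (E), there is a state $(A_1,t_1,I,p_1)$ such that $\operatorname{dist}(p_1,y)\le2\eta_1$ and the closed $e^{-t_1}$-ball about $A_1$ lies in $\mathcal W$. From now on, $t_k$ denotes the starting time of stage $k$.

*Stage $k$* starts from a state $(A_k,t_k,z_k,p_k)$ with $z_k\in Z_k$ and $\operatorname{dist}(p_k,y)\le2\eta_k$. It has two steps.

1. Follow an **arbitrary** $\eta_k$-loop $(q_k,T_k)$. This gives a state $(A_k',t_k+T_k,z_k',p_k')$.
2. Follow the fixed realization of the route assigned to $z_k'$.

By (6.2) and the inequality $e^{-1/\eta}\le\eta$, the first step gives $z_k'\in Z_k'$ and $\operatorname{dist}(p_k',y)\le2\eta_k$. Likewise, the second gives $z_{k+1}\in Z_{k+1}$ and $\operatorname{dist}(p_{k+1},y)\le2\eta_{k+1}$. So the construction continues indefinitely.

A step of stage $k$ starting at time $t$ changes the matrix by at most $\epsilon_ke^{-t}$. Hence the matrices converge to some $A_\infty\in\mathcal W$. Every state $(A,t,z,p)$ occurring in stage $k$ satisfies
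$$\|A_\infty-A\|\le2^{1-k}e^{-t}.\tag{6.3}$$

**Lemma 6.1.** *For every choice of the loops, $\ell(A_\infty)=c$.*

*Proof.* Apply (6.3) to the state at the end of a step of stage $k$. It shows that, throughout this step, the orbit of $u_{A_\infty}\mathbb Z^d$ is within $2^{1-k}$ of the orbit produced by the step.

During the first step, the limiting orbit therefore lies within $2^{1-k}+2\epsilon_k$ of $z_kK$, on which $\phi>c$. During the second step, its trace is within Hausdorff distance $2^{1-k}+2\epsilon_k$ of $z_k'C_{k,z_k'}$. The minimum of $\phi$ on that set lies in $(c,c+1/k)$.

These time intervals cover $[t_1,\infty)$. The claim follows from (2.1) and the uniform continuity of $\phi$. ∎

**Proposition 6.2.** *If $(K,y)$ is rich and $0<c<\min\phi(K)$, then $\{\ell=c\}\cap\mathcal W$ is uncountable for every nonempty open $\mathcal W$.*

*Proof.* Given any sequence of matrices $(J_k)$, we choose the loops so that $A_\infty\ne J_k$ for all $k$.

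For every small $\eta$, some $\eta$-loop has $u\ne I$ in its normal form. Otherwise $M$ would stabilize $E^-$, contrary to $\mathfrak m^+\neq0$.

By Lemma 5.1(a), at stage $k$ we thus have a sequence of $\eta_k$-loops with lengths tending to infinity and starting points tending to $uy$, for some small $u\in U\setminus\{I\}$. Realizations of $(K,I)$ give another such sequence, with starting points tending to $y$.

We have $B(p_k,y)\ne B(p_k,uy)$, since $u\notin ZU^-$. So the resulting matrices $A_k'$ have different limits along the two sequences. One of these limits is not $J_k$. We can therefore choose the loop so that $\|A_k'-J_k\|>e^{-t_k-T_k}$. Then (6.3) gives $A_\infty\neq J_k$. ∎

## 7. Dimension, and the proofs of Theorems A and B

We use the variational principle for entropy and the Brin–Katok theorem [BK], which states the following. Let $f$ be a continuous map of a compact metric space, and let $\mu$ be a nonatomic ergodic invariant probability measure of finite entropy. Then, for $\mu$-almost every $q$,
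$$\lim_{\delta\to0}\liminf_{j\to\infty}-\tfrac1j\log\mu\{q':\operatorname{dist}(f^iq,f^iq')<\delta\text{ for }0\le i\le j\}=h_\mu(f).$$

**Lemma 7.1.** *Let $c>0$ and $0<s<\dim\{\ell>c\}$. There is a base $(K,y)$ with $\min\phi(K)>c$ and $\dim\mathfrak m^+\ge s$ that has the following property.*

*For each small $\eta$, there are a constant $b(\eta)$ and arbitrarily large $T$ admitting a probability measure $\mu_{\eta,T}$ on starting points of $\eta$-loops of length $T$, such that*
$$\mu_{\eta,T}\{q:\|B(p,q)-J\|\le r\}\le b(\eta)\,r^s\tag{7.1}$$
*for all matrices $J$, all $r>0$, and all $p$ with $\operatorname{dist}(p,y)\le2\eta$.*

*Proof.* For $c'>c$, the set $Y=\{x:\phi(g_tx)\ge c'\text{ for all }t\ge0\}$ is compact and forward invariant. By countable stability of dimension, we can choose $c'$ and an integer $j_0$ so that $\{A:g_{j_0}u_A\mathbb Z^d\in Y\}$ has dimension greater than $s$. Put $x_1=g_{j_0}\mathbb Z^d$. For any small $\delta>0$, there is then a set $\mathcal B$ of matrices, of diameter less than $\delta$ and dimension greater than $s$, with $u_Bx_1\in Y$ for all $B\in\mathcal B$.

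If $B,B'\in\mathcal B$ and $\|B-B'\|\ge\delta e^{-j}$, then $e^i\|B-B'\|\in[\delta,e\delta]$ for some $0\le i\le j$. For $\delta$ small in terms of $Y$, the points $g_iu_Bx_1$ and $g_iu_{B'}x_1$ are then at least $\delta/2$ apart. So the topological entropy of $g_1|_Y$ is at least the upper box dimension of $\mathcal B$, which exceeds $s$. It is finite because $g_1$ is smooth and $Y$ is compact.

Choose a $g_1$-ergodic measure $\mu$ on $Y$ of entropy greater than $s$. By Brin–Katok, there are $\delta_1,b>0$ and a compact set $Q\subset\operatorname{supp}\mu$ of positive measure such that
$$\mu\{q':\operatorname{dist}(g_iq,g_iq')<\delta_1\text{ for }0\le i\le j\}\le be^{-sj}\qquad(q\in Q,\ j\ge0).\tag{7.2}$$
Let $K$ be the $\omega$-limit set, under the flow, of a $\mu$-generic point of $Y$. Then $\operatorname{supp}\mu\subset K\subset Y$, so $\min\phi(K)>c$. Take $y\in\operatorname{supp}(\mu|_Q)$, and put $Q_\eta=Q\cap\mathcal N_\eta(y)$.

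By the ergodic theorem, infinitely many integers $T>1/\eta$ satisfy
$$\mu(Q_\eta\cap g_{-T}Q_\eta)\ge\tfrac12\mu(Q_\eta)^2.$$
For such $T$, let $\mu_{\eta,T}$ be the normalized restriction of $\mu$ to this intersection. Every point of the intersection starts an $\eta$-loop of length $T$.

If $q,q'\in Q_\eta$ both lie in the set in (7.1), then (2.3) gives
$$\operatorname{dist}(g_iq,g_iq')\le O(\eta)+2re^i\qquad(i\ge0).$$
For small $\eta$, this is less than $\delta_1$ whenever $e^i\le\delta_1/(4r)$. Thus (7.2) implies (7.1), with a constant independent of $T$.

Finally, identify $\mathfrak m^+$ with a space of $m\times n$ matrices. By Lemmas 3.1 and 3.2(a), $B(y,q)$ is within $e^{-T}$ of the unit ball of $\mathfrak m^+$ for every $\eta$-loop $(q,T)$. These values are covered by $O(e^{T\dim\mathfrak m^+})$ balls of radius $2e^{-T}$. Applying (7.1) and letting $T\to\infty$ gives $\dim\mathfrak m^+\ge s$. ∎

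Put $s_0=0$ if $\min(m,n)=1$, and $s_0=mn-1$ otherwise.

**Proposition 7.2.** *If $c>0$ and $\dim\{\ell>c\}>s_0$, then for every nonempty open $\mathcal W$,*
$$\dim(\{\ell=c\}\cap\mathcal W)\ge\dim\{\ell>c\}.$$

*Proof.* Let $s_0<s<\dim\{\ell>c\}$. The base given by Lemma 7.1 is rich. Run the construction of Section 6, choosing the points $q_k$ independently with laws $\mu_{\eta_k,T_k}$. The lengths $T_k$ are deterministic and will be fixed below. By Lemma 6.1, $A_\infty$ is a random element of $\{\ell=c\}\cap\mathcal W$.

Put $S_k=t_1+T_1+\dots+T_{k-1}$. Then
$$0\le t_k-S_k\le R_1+\dots+R_{k-1},\qquad A_k'=A_k+e^{-t_k}z_k\cdot B(p_k,q_k).$$
The state at the start of stage $k$ is a Borel function of $q_1,\dots,q_{k-1}$, and $z_k$ lies in the compact set $Z_k$. So (7.1) gives
$$\mathbb P\big(\|A_k'-J\|\le2r\ \big|\ q_1,\dots,q_{k-1}\big)\le b_k\,(e^{S_k}r)^s\tag{7.3}$$
for all $J$ and $r>0$. Here $b_k\ge1$ depends on $\eta_k$, $Z_k$ and $R_1,\dots,R_{k-1}$, but on none of the $T_j$. We can therefore choose the $T_j$ so large that $\log(b_1\cdots b_k)=o(S_k)$.

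Let $e^{-S_{k+1}}\le r<e^{-S_k}$. By (6.3), $\|A_\infty-A_j'\|\le e^{-S_{j+1}}$ for all $j$. So the event $\|A_\infty-J\|\le r$ implies
$$\|A_j'-J\|\le2e^{-S_{j+1}}\quad(j<k),\qquad\|A_k'-J\|\le2r.$$
Multiplying the conditional bounds (7.3), we obtain
$$\mathbb P(\|A_\infty-J\|\le r)\le\Big(\prod_{j<k}b_je^{-sT_j}\Big)b_k(e^{S_k}r)^s=e^{st_1}b_1\cdots b_k\,r^s\le r^{s-o(1)}$$
as $r\to0$, uniformly in $J$. The mass distribution principle gives dimension at least $s$. Now let $s$ increase to $\dim\{\ell>c\}$. ∎

**Proof of Theorem A.** Suppose that $\dim\{\ell\ge c\}>s_0$. The set $\{\ell\ge c\}$ is the union of $\{\ell=c\}$ and $\{\ell>c\}$. If the second of these has smaller dimension than the union, (1.2) is immediate. Otherwise (1.2) follows from Proposition 7.2. Thus (1.2) holds whenever its right side exceeds $s_0$, and $s_0\le mn-1$.

Since $\dim\{\ell>0\}=mn$, we have $\dim\{\ell\ge c\}>mn-1$ for all small $c>0$. All these $c$ therefore belong to $\mathbb L$, as does $0$. The asymptotic formula follows from (1.1). ∎

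**Proof of Theorem B.** There are uncountably many badly approximable $A$, so $c_*>0$. The level set $\{\ell=0\}$ has full measure.

Let $0<c<c_*$, and choose $A$, not of Perron type, with $\ell(A)>c$. Let $K$ be the $\omega$-limit set of $u_A\mathbb Z^d$, and let $y\in K$. Then $\min\phi(K)=\ell(A)>c$, and the base is rich by Lemma 3.3(b). Proposition 6.2 proves (1).

Values above $c_*$ come only from the countably many $A$ of Perron type. This proves (2).

For (3), we have just proved (1.2) when its right side exceeds $s_0=0$. It is trivial when that side is zero. ∎

## 8. Proof of Theorem C

Let $(m,n)=(2,1)$, with Euclidean norms, and let $\phi$ be the function in Dani's correspondence. Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$, and put $\mathsf N(\mathbf p,\mathbf q)=|\mathbf p|^2|\mathbf q|$. Then
$$\inf_{t\in\mathbb R}\phi(g_tx)=\inf\mathsf N(x\setminus0).$$

Let $H$ be the group of linear maps preserving $\mathsf N$. It has finitely many components. Its identity component $H^\circ\subset Z$ is generated by the flow and the rotations of $\mathbb C$.

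Let $\beta>1$ be the real root of $\beta^3=\beta+1$. Let $y_0\in X$ be the Minkowski embedding of $\mathbb Z[\beta]$, rescaled to covolume one. By the unit theorem, $\mathcal T=Hy_0$ is a finite union of compact $H^\circ$-orbits. We use two classical results.

* **Davenport–Mahler** [DM]: $L=2/\sqrt{23}$.
* **Davenport, Mordell** ([Da], [Mo]; see [C, Chapter X]): every $x\in X$ satisfies $\inf\mathsf N(x\setminus0)\le2/\sqrt{23}$. If equality holds and the infimum is attained, then $x\in\mathcal T$.

For $c>0$, let $Y_c=\{x:\phi(g_tx)\ge c\text{ for all }t\in\mathbb R\}$. This set is compact and invariant, and $\mathcal T\subset Y_L$. The next lemma is an isolation statement in the style of Davenport and Rogers [DR].

**Lemma 8.1.** $Y_L=\mathcal T$.

*Proof.* Suppose that points $x_i\in Y_L\setminus\mathcal T$ converge to $y\in\mathcal T$. Write $x_i=\exp(D_i)\tau_iy$, where $\tau_i\to I$ in $H^\circ$, and $0\ne D_i\to0$ in a fixed complement of $\operatorname{Lie}H$ in $\mathfrak{sl}_3$. After passing to a subsequence,
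$$D_i/\|D_i\|\longrightarrow D=\begin{pmatrix}P&Q\\R&S\end{pmatrix}\notin\operatorname{Lie}H.$$

The lattice $y$ contains vectors $(\mathbf p_j,\mathbf q_j)=(\beta'^j\mathbf p_0,\beta^j\mathbf q_0)$, $j\in\mathbb Z$, on which $\mathsf N=L$. Here $\beta'$ is a complex conjugate root of $\beta$. No nonzero power of $\beta'$ is real, since otherwise the same power of the unit $\beta>1$ would be rational. So $\xi_j=\mathbf p_j/\mathbf q_j$ tends to $0$ as $j\to\infty$ and to infinity as $j\to-\infty$, with dense directions in both cases.

We have $\mathsf N(\exp(D_i)\tau_i(\mathbf p_j,\mathbf q_j))\ge L=\mathsf N(\tau_i(\mathbf p_j,\mathbf q_j))$. Hence the derivative of $\log\mathsf N$ along $D$ at $(\mathbf p_j,\mathbf q_j)$ is nonnegative:
$$\frac{2\langle P\xi_j+Q,\xi_j\rangle}{|\xi_j|^2}+R\xi_j+S\ge0\qquad(j\in\mathbb Z).$$
Letting $j\to\pm\infty$ forces $Q=0$ and $R=0$. Then $2\langle P\xi,\xi\rangle+S\ge0$ on the unit circle. This function has mean $\operatorname{tr}D=0$, so it vanishes identically. Thus $D\in\operatorname{Lie}H$, a contradiction.

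It follows that $Y_L\setminus\mathcal T$ is compact and invariant. Suppose that it is nonempty. By the Davenport–Mordell bound, the minimum of $\phi$ on it equals $L$. At a minimizing lattice, the infimum of $\mathsf N$ equals $L$ and is attained by a shortest vector. That lattice therefore lies in $\mathcal T$, which is again a contradiction. ∎

**Proof of Theorem C.** Fix a small $\delta>0$. By Lemma 8.1 and compactness, $Y_c\subset\mathcal N_\delta(\mathcal T)$ for some $0<c<L$.

Let $\ell(A)\ge c$. The $\omega$-limit set of $u_A\mathbb Z^3$ lies in $Y_c$. So, for all large integers $j$,
$$g_ju_A\mathbb Z^3=h_jy_j,\qquad y_j\in\mathcal T,\quad|h_j|<\delta.$$
The points $g_1y_j$ and $y_{j+1}$ of $\mathcal T$ are $O(\delta)$-close. Hence $g_1y_j=\tau_jy_{j+1}$ for a small $\tau_j\in H^\circ$. If $\delta$ is small compared with the injectivity radius along $\mathcal T$, this implies $h_{j+1}=g_1h_jg_{-1}\tau_j$. Therefore
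$$h_{j+1}E^-=g_1h_jE^-.$$

All the lines $h_jE^-$ stay near $E^-$, whereas $g_1$ multiplies the chart at $E^-$ by $e$. So $h_jE^-=E^-$. The field $\mathbb Q(\beta)$ acts on $\mathbb Qy_j$ and commutes with the flow. By Lemma 2.1, $A$ is of Perron type.

Thus $c_*\le c<L$. The set $\mathbb L$ contains $0$, has supremum $L$, and meets $(c_*,L)$ in a countable set. So it is not an interval. ∎
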